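\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,geometry,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathbb B}
\newcommand{\cN}{\mathcal N}
\newcommand{\dd}{\,\mathrm d}
\newcommand\norm[1]{\lVert #1\rVert}
\newcommand\ex[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem*{remark*}{Remark}

\begin{document}

\title{Plasma oscillations and screening in the electron gas at arbitrary density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the ground state of the three-dimensional electron gas with point Coulomb interactions, at arbitrary density and uniformly in the volume. First, we prove that the local particle number and the local $L^2$ norm of the electrostatic potential have bounded moments of all orders. We then show that the plasmon exhausts the $f$-sum rule at long wavelengths. More precisely, a density wave with wave vector $k$ is an approximate eigenvector of the square of the many-body Hamiltonian, with the squared plasma frequency as eigenvalue and an error of order $|k|$. Consequently, the exact dielectric function equals $1-\omega_p^2/z^2+O(|k|^2)$ at non-real frequencies, and the exact exchange-correlation kernel stays bounded as $k\to0$. We also obtain the area law for charge fluctuations: the variance of the number of electrons in a large ball is comparable to its surface. The proofs require no small parameter, no decay of correlations, and no knowledge of the phase of the gas.
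\end{abstract}

\tableofcontents

\section{Introduction}

The electron gas, or jellium, consists of electrons moving in a uniform neutralizing background. It is the basic model of a metal and the reference system of density functional theory. Its best known collective property is the plasma oscillation: a long density wave oscillates at the frequency $\omega_p=\sqrt{4\pi\rho}$, where $\rho$ is the density \cite{BP}.

This prediction is usually derived from the Dyson equation for the density-density response function, which in Fourier variables reads
\[
\widehat\chi=\widehat\chi_0+\widehat\chi_0\Bigl(\frac{4\pi}{|k|^2}+f_{\rm xc}\Bigr)\widehat\chi .
\]
Here $\chi$ and $\chi_0$ are the response functions of the interacting and the free gas, and $f_{\rm xc}$ is the exchange-correlation kernel. The random phase approximation (RPA) sets $f_{\rm xc}=0$. For the dielectric function $\varepsilon=(1+4\pi|k|^{-2}\widehat\chi)^{-1}$, it gives
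\begin{equation}\label{eq:drude}
\varepsilon(k,z)=1-\frac{\omega_p^2}{z^2}+O(|k|^2),\qquad k\to0 .
\end{equation}
Although the RPA is a high-density approximation, \eqref{eq:drude} is believed to be exact at every density \cite{PN}. Equivalently, $f_{\rm xc}$ should stay bounded as $k\to0$, which is the premise of the frequency-dependent local density approximation \cite{GK}. A second prediction concerns the number of electrons in a ball of radius $R$. Because of screening, its variance should be of order $R^2$ rather than $R^3$ \cite{MY,Lebowitz}. This is the strongest form of hyperuniformity \cite{TS}.

The existing derivations of these two statements rest on hypotheses that have not been verified, such as Fermi liquid behavior \cite{PN}, decay of correlations \cite{MY,Lebowitz,Martin}, or properties of the infinite-volume dynamics \cite{MS}. Unconditional results in large volume have mostly concerned the energy \cite{LN,GS}; see also the recent upper bound \cite{BLPS} in a high-density scaling. Plasmons have been studied for effective bosonic Hamiltonians and in the mean-field regime, where the volume is fixed and the coupling tends to zero \cite{Ben,CHN,OY}. For classical Coulomb gases, local laws were proved in \cite{RS,AS}, and hyperuniformity in two dimensions in \cite{Leble}. We are not aware of a proof of either prediction for the three-dimensional quantum gas at any fixed density.

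Our starting point is the treatment of the Dyson equation by Corso \cite{Corso}. There, the response function is written as the resolvent of a \emph{Casida operator}
\begin{equation}\label{eq:casida}
H_\#^2+2H_\#^{\frac12}B^*FBH_\#^{\frac12},
\end{equation}
evaluated on the vectors $H_\#^{1/2}B^*f$. In this formula, $H_\#$ is the reference Hamiltonian minus its ground state energy, $B^*f$ is the density fluctuation created by $f$, and $F$ is the interaction kernel. For a uniform gas, the $f$-sum rule reads $2BH_\#B^*=-\rho\Delta$. Hence, if $F$ is the Coulomb kernel, the second term in \eqref{eq:casida} multiplies $H_\#^{1/2}B^*f$ by $\omega_p^2$. We show that at long wavelengths the square of the \emph{interacting} Hamiltonian does the same. The factor $H_\#^{1/2}$ is essential for this. It turns squared norms into double commutators, which can be bounded by the volume without any decay of correlations.

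Our results, which hold at every density and uniformly in the volume, are the following.
\begin{enumerate}[label=(\arabic*)]
\item The electrostatic potential and the particle number obey local bounds in all moments.
\item The plasmon carries all but a fraction $O(|k|^2)$ of the $f$-sum rule. This proves \eqref{eq:drude} and the boundedness of $f_{\rm xc}$ at non-real frequencies.
\item The particle number variance in a ball is bounded above and below by multiples of $R^2$.
\end{enumerate}

\begin{remark*}[Origin of the other ingredients]
The use of the maximum principle to locate a favorable place for a particle goes back to an argument of Lieb for classical ground states (see \cite{LRY}). It was developed for classical Gibbs states by Thoma \cite{Thoma}. Our inequality for removing a particle is of Hoffmann-Ostenhof type \cite{HO}. The displacement that moves colliding electrons together is related to backflow \cite{FC} and to Hunziker's distortion of Coulomb singularities \cite{Hunziker}. The third-moment sum rule is classical \cite{Puff}.
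\end{remark*}

\section{Main results}

Let $\T=(\R/L\mathbb Z)^3$, and let
\[
V(x)=\frac{4\pi}{L^3}\sum_{k\neq0}\frac{e^{ik\cdot x}}{|k|^2}
\]
be the periodic Coulomb potential. Wave vectors always belong to $(2\pi/L)\mathbb Z^3$. The Hamiltonian of the electron gas is
\[
H_N=T+U,\qquad T=-\frac12\sum_{j=1}^N\Delta_j,\qquad U=\sum_{i<j}V(x_i-x_j).
\]
It acts on antisymmetric wave functions with spin, its domain consists of the $H^2$ functions, and its lowest eigenvalue is denoted by $E_N$. All statements and proofs hold equally for bosons and for any number of spin states.

\begin{assumption}\label{ass}
Two numbers $0<\rho_-\le\rho_+<\infty$ are fixed, and the following holds.
\begin{enumerate}[label=(\roman*)]
\item (Density) $\rho=N/L^3$ belongs to $[\rho_-,\rho_+]$, and $L\ge L_0(\rho_\pm)$.
\item (Ground state) $\Psi$ is a normalized ground state of $H_N$ with a definite total momentum.
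\end{enumerate}
\end{assumption}

Since $H_N$ commutes with translations, such a ground state always exists. It need not be unique, and crystalline order is allowed. We write $\ex{A}=\ex{\Psi,A\Psi}$ and set
\[
H_\#=H_N-E_N,\qquad B^*f=\Bigl(\sum_{j=1}^Nf(x_j)-\rho\int_\T f\Bigr)\Psi,\qquad \omega_p^2=4\pi\rho .
\]
Assumption~\ref{ass} is in force from now on. No constant depends on $L$, $N$, $\Psi$ or $k$.

\subsection{The electrostatic potential}

A configuration $X=(x_1,\dots,x_N)$ and the background together generate the potential
\[
\phi(y)=\sum_{j=1}^NV(y-x_j).
\]
Let $\cN(\Omega)$ be the number of particles in $\Omega$, and let $\B_r(y)$ be the ball of radius $r$ about $y$, with $\B_r=\B_r(0)$. Our first result says that the long range of $V$ is screened.

\begin{theorem}[Local bounds]\label{thm:local}
For every $p\ge1$ there is $C_p=C_p(\rho_\pm)$ such that
\[
\bigl\langle\cN(\B_1)^p\bigr\rangle+\Bigl\langle\Bigl(\int_{\B_1}\phi(y)^2\dd y\Bigr)^{p}\Bigr\rangle\le C_p .
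\]
\end{theorem}

\begin{remark*}[Comparison with the energy bound]
For independent uniformly distributed particles, $\ex{\phi(0)^2}$ grows linearly in $L$. A bound on the energy per volume controls the second moment of the smeared field $\nabla\phi$, but not that of $\phi$.
\end{remark*}

\subsection{The plasmon}

For $k\neq0$, let $e_k(x)=|k|^{-1}\cos(k\cdot x)$. The $f$-sum rule (see \eqref{eq:ims}) states that $\norm{H_\#^{1/2}B^*e_k}^2=N/4$. We denote by $\mu_k$ the spectral measure of $H_\#$ in the unit vector $2N^{-1/2}H_\#^{1/2}B^*e_k$. It is a probability measure on $(0,\infty)$, and it describes how the oscillator strength is distributed over the excitation energies. The central result of this paper is that $\mu_k$ concentrates at $\omega_p$.

\begin{theorem}[Concentration at the plasma frequency]\label{thm:plasmon}
There is $C=C(\rho_\pm)$ such that, for $0<|k|\le1$,
\begin{equation}\label{eq:plasmon}
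\int\frac{(\omega^2-\omega_p^2)^2}{(1+\omega)^2}\dd\mu_k(\omega)\le C|k|^2 .
\end{equation}
In particular, $\mu_k\{|\omega-\omega_p|\ge\delta\}\le C|k|^2/\delta^2$ for every $\delta>0$.
\end{theorem}

\begin{remark*}[The weight at high frequencies]
The denominator in \eqref{eq:plasmon} accommodates the singularity of $V$. For electrons with spin, $\int\omega^4\dd\mu_k$ is expected to diverge because of close collisions \cite{GL}.
\end{remark*}

\subsection{Applications}

The response function at wave vector $k$ is defined for $t\ge0$ by
\[
\chi(k,t)=-\frac{2\ex{B^*e_k,\sin(tH_\#)B^*e_k}}{\norm{e_k}_{L^2}^2}=-\rho|k|^2\int\frac{\sin\omega t}{\omega}\dd\mu_k(\omega).
\]
Its Fourier transform in time is
\begin{equation}\label{eq:chihat}
\widehat\chi(k,z)=\rho|k|^2\int\frac{\dd\mu_k(\omega)}{z^2-\omega^2},\qquad \operatorname{Im}z>0 .
\end{equation}
We define $\widehat\chi_0$ in the same way from a plane-wave ground state of $T$. As in the introduction, we put
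\[
\varepsilon=\Bigl(1+\frac{4\pi}{|k|^2}\widehat\chi\Bigr)^{-1},\qquad f_{\rm xc}=\frac1{\widehat\chi_0}-\frac1{\widehat\chi}-\frac{4\pi}{|k|^2}.
\]

\begin{corollary}[Dielectric function and exchange-correlation kernel]\label{cor:eps}
Let $K$ be a compact subset of the open upper half-plane. There are $k_0,C>0$, depending only on $K$ and $\rho_\pm$, such that for $z\in K$ and $0<|k|\le k_0$,
\[
\Bigl|\varepsilon(k,z)-1+\frac{\omega_p^2}{z^2}\Bigr|\le C|k|^2\qquad\text{and}\qquad|f_{\rm xc}(k,z)|\le C .
\]
\end{corollary}

In the time domain, the oscillation persists for all times $t\ll|k|^{-1}$.

\begin{corollary}[Plasma oscillations]\label{cor:time}
For $0<|k|\le1$ and $t\ge0$,
\[
\Bigl|\frac{4\pi}{|k|^2}\chi(k,t)+\omega_p\sin(\omega_pt)\Bigr|\le C|k|^2(1+t)^2 .
\]
\end{corollary}

The last application concerns charge fluctuations and the structure factor $S(k)=N^{-1}\ex{|\sum_je^{ik\cdot x_j}|^2}$.

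\begin{corollary}[Area law]\label{cor:area}
We have
\begin{equation}\label{eq:S}
\frac1{L^3}\sum_{k\ne0}\frac{S(k)}{|k|^4}\le C,\qquad S(k)\ge\frac{|k|^2}{2\omega_p}\bigl(1-C|k|^2\bigr)\quad(0<|k|\le1).
\end{equation}
Moreover, $\Var\cN(\B_R)\le CR^2$ for all $R<L/2$, and $\Var\cN(\B_R)\ge cR^2$ for $C\le R\le cL$.
\end{corollary}

\begin{remark*}[What is not proved]
The constants in Corollary~\ref{cor:eps} degenerate as $K$ approaches the real axis, so we make no claim about the static limit $z=0$. The upper bound on $S$ in \eqref{eq:S} is an integrated one. A pointwise bound would have to exclude Bragg peaks at small wave vectors, which we do not do.
\end{remark*}

\textit{Outline of the paper.} Section~\ref{sec:background} collects elementary facts on the Coulomb potential and on commutators. In Section~\ref{sec:proofs} we prove the two theorems and then the corollaries. The appendix contains the third-moment sum rule.

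\subsection*{Notation}

We write $a\lesssim b$ for $a\le Cb$. The constants $c,C>0$ may depend on $\rho_\pm$ and on fixed exponents and radii. On $\T$, $|x|$ is the distance to the origin. For a function $g$ of the configuration, $\nabla g$ is its gradient in all $3N$ variables, $\norm{g}_p=\ex{|g|^p}^{1/p}$, and $g_\pm=\max(\pm g,0)$. For a field such as $\phi(y)$, derivatives are taken in $y$ unless a particle index is attached, and a missing argument in an expectation means $y=0$. By Assumption~\ref{ass}, the law of such a field is translation invariant.

\section{Mathematical background}\label{sec:background}

\subsection{Splitting of the Coulomb potential}

Take a smooth, radial, non-increasing function of integral one that is positive exactly on $\B_{1/2}$. Rescale it to a function $\theta_0$ of integral one on $\B_{\epsilon/2}$, and let $\theta=\theta_0*\theta_0$. Then $\theta$ is radial, non-increasing and positive exactly on $\B_\epsilon$. Moreover, $\widehat\theta\ge0$, and $\sqrt\theta$ is Lipschitz because $\theta$ is smooth and non-negative. We have $\theta\ge c_1\epsilon^{-3}$ on $\B_{\epsilon/2}$ with $c_1$ independent of $\epsilon$, and we fix $\epsilon\le1$ such that
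\begin{equation}\label{eq:epsilon}
\rho_+\epsilon^3\le c_1/2 .
\end{equation}
By Newton's theorem,
\[
V=W+v-L^{-3}\!\int v,\qquad W=\theta*V,\qquad v(x)=\int_{|y|>|x|}\Bigl(\frac1{|x|}-\frac1{|y|}\Bigr)\theta(y)\dd y .
\]
Thus $0\le v(x)\lesssim\theta(x)/|x|$, and $v\ge c$ on $\B_{\epsilon/2}$. The function $V(x)-|x|^{-1}$ has the form $L^{-1}h(x/L)$ with $h$ smooth on the unit cell. Hence $|W|\lesssim1$ and $|\nabla W(x)|\lesssim(1+|x|)^{-2}$. We write $U=U_W+U_v+\mathrm{const}$ accordingly, and define
\[
\Phi=\theta*\phi,\qquad\sigma(y)=\sum_j\theta(y-x_j),\qquad n=\sum_j(1+|x_j|)^{-4}.
\]
These functions satisfy
\begin{equation}\label{eq:poisson}
-\Delta\Phi=4\pi(\sigma-\rho),\qquad\ex{\Phi}=0,\qquad\sum_j|\nabla_j\Phi(0)|^2\lesssim n .
\end{equation}
The potential felt by the $j$th particle is
\begin{equation}\label{eq:phij}
\phi_j\coloneqq\sum_{i\ne j}V(x_j-x_i)=\Phi(x_j)+\sum_{i\neq j}v(x_j-x_i)+O(1).
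\end{equation}

\begin{lemma}[Mean value inequalities]\label{lem:mean}
Let $Y=C+C\int_{\B_4}\Phi_-$ with $C$ large. Then, for $|y|\le1$,
\[
\Phi(y)\ge-Y\qquad\text{and}\qquad\Phi(y)\ge c\,\Phi_+(0)-Y-Cn .
\]
\end{lemma}

\begin{proof}
Since $\Delta\Phi\le4\pi\rho$, the value $\Phi(y)$ is at least the average of $\Phi$ over $\B_3(y)$ minus a constant. Hence $\Phi(y)\ge c\int_{\B_2}\Phi_+-Y$. On $\B_2$ we also have $-\Delta\Phi\lesssim n$, so that $\Phi_+(0)\lesssim\int_{\B_2}\Phi_++n$.
\end{proof}

\subsection{Quadratic forms and commutators}

Let $q$ be the quadratic form of $H_N-E_N$ on $H^1$ functions, with no symmetry imposed. For a real Lipschitz function $f$ on $\T^N$, the equation $H_N\Psi=E_N\Psi$ gives
\begin{equation}\label{eq:ims}
q(f\Psi)=\tfrac12\ex{|\nabla f|^2}.
\end{equation}
The choice $f=\sum_je_k(x_j)$ is the $f$-sum rule.

To a real vector field $\xi=(\xi_1,\dots,\xi_N)$ on $\T^N$ we associate the antisymmetric operator $D_\xi=\xi\cdot\nabla+\frac12\dv\xi$. For a function $f$ and a real symmetric matrix field $a$, we have
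\begin{equation}\label{eq:comm}
\begin{gathered}
[T,f]=-D_{\nabla f},\qquad[f,D_\xi]=-\xi\cdot\nabla f,\qquad\bigl[f,-\tfrac12\dv a\nabla\bigr]=D_{a\nabla f},\\
[T,D_\xi]=-\tfrac12\dv\,(\nabla\xi+\nabla\xi^{\mathsf T})\nabla-\tfrac14(\Delta\dv\xi).
\end{gathered}
\end{equation}
In weak form, the second and third identities involve only one derivative of $f$. They therefore apply to $f=U\in W^{1,1}$.

\subsection{Three classical estimates}

We use Hardy's inequality $\norm{g/|x|}_{L^2(\T)}\lesssim\norm{g}_{H^1(\T)}$ and the Calder\'on--Zygmund inequality \cite[Chapter VII]{SW}
\begin{equation}\label{eq:CZ}
\norm{\nabla^2V*h}_{L^4(\T)}\lesssim\norm{h}_{L^4(\T)} .
\end{equation}
The constant in \eqref{eq:CZ} does not depend on $L$, by scaling. We also use Friedrichs' lemma \cite[Lemma 17.1.5]{Hormander}: if $J_\delta$ is a standard mollifier on $\T^N$, $a$ is smooth and $g\in L^2$, then $[a,J_\delta]g\to0$ in $H^1$. Consequently, if $A$ is a second-order operator with smooth coefficients, $\Psi\in H^2$ and $A\Psi\in H^1$, then
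\begin{equation}\label{eq:friedrichs}
J_\delta\Psi\to\Psi\ \text{ in }H^2,\qquad AJ_\delta\Psi\to A\Psi\ \text{ in }H^1 .
\end{equation}

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:local}}

The idea is that a ground state has few particles where the potential is high, since removing them would lower the energy. Likewise, it has little free room where the potential is low. The Poisson equation forces the opposite correlation, as the first lemma shows.

\begin{lemma}[Maximum principle]\label{lem:max}
If $F:\R\to\R$ is locally Lipschitz and non-decreasing, then $\ex{F(\Phi)(\sigma-\rho)}\ge0$.
\end{lemma}

\begin{proof}
For each configuration, $4\pi\int_\T F(\Phi)(\sigma-\rho)=\int_\T F'(\Phi)|\nabla\Phi|^2\ge0$. Take the expectation and use translation invariance.
\end{proof}

Let $\lambda_N=E_N-E_{N-1}$.

\begin{lemma}[Removing a particle]\label{lem:remove}
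Let $\eta$ and $F$ be real Lipschitz functions on $\T$ and $\T^N$, respectively, with $F$ symmetric. Set $f_j=\eta(x_j)F$. Then
\[
\sum_j\Bigl(\tfrac12\norm{\nabla_j(f_j\Psi)}^2+\ex{f_j^2(\phi_j-\lambda_N)}\Bigr)\le\Bigl\langle F^2\sum_j|\nabla\eta(x_j)|^2+|\nabla F|^2\sum_j\eta(x_j)^2\Bigr\rangle .
\]
\end{lemma}

\begin{proof}
We have $H_N=-\frac12\Delta_j+\phi_j+H_{N-1}$, where $H_{N-1}$ acts on the other particles. The function $f_j\Psi$ is antisymmetric in those particles, so $H_{N-1}\ge E_{N-1}$ on it. Thus the $j$th term on the left is at most $q(f_j\Psi)$. Now apply \eqref{eq:ims}.
\end{proof}

\begin{lemma}[Inserting a particle]\label{lem:insert}
There is a function $0\le G\le1$ on $\T^N$ such that, for every non-negative, non-increasing, locally Lipschitz function $F$,
\begin{align}
\ex{F(\Phi)G^2}&\ge\tfrac12\ex{F(\Phi)},\label{eq:room}\\
\lambda_{N+1}\ex{F(\Phi)^2G^2}&\le\ex{F(\Phi)^2G^2\Phi}+C\ex{F(\Phi)^2}+C\ex{F'(\Phi)^2n}.\label{eq:insert}
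\end{align}
\end{lemma}

\begin{proof}
Let $G=\prod_j\eta(x_j)$, where $0\le\eta\le1$ is smooth, vanishes on $\B_{\epsilon/4}$ and equals one outside $\B_{\epsilon/2}$. Then
\[
1-G^2\le\cN(\B_{\epsilon/2})\le c_1^{-1}\epsilon^3\sigma(0),\qquad|\nabla G|^2\lesssim\sigma(0).
\]
Lemma~\ref{lem:max} gives $\ex{F(\Phi)\sigma}\le\rho\ex{F(\Phi)}$, and the same with $F^2$ in place of $F$. Together with \eqref{eq:epsilon}, this proves \eqref{eq:room}.

Next, let $u\in C_c^\infty(\B_{\epsilon/8})$ be radial and normalized, with any spin, and abbreviate $F=F(\Phi(0))$. We use $u\wedge(FG\Psi)$ as a trial state for $H_{N+1}$. The $N+1$ terms of the antisymmetrization have disjoint supports, so there are no exchange terms. By \eqref{eq:ims},
\[
\lambda_{N+1}\ex{F^2G^2}\le\tfrac12\ex{|\nabla(FG)|^2}+\bigl\langle F^2G^2\bigl(\tfrac12\norm{\nabla u}^2+|u|^2*\phi\bigr)\bigr\rangle .
\]
Newton's theorem gives $|u|^2*V\le W+v+CL^{-3}$. On the support of $G$ we have $|x_j|\ge\epsilon/4$, hence $v(x_j)\lesssim\theta(x_j)$. There we obtain $|u|^2*\phi(0)\le\Phi(0)+C\sigma(0)+C$. Finally, $|\nabla(FG)|^2\lesssim F^2\sigma(0)+F'^2n$ by \eqref{eq:poisson}, and $\ex{F^2\sigma}\le\rho\ex{F^2}$.
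\end{proof}

These lemmas use only an upper bound on the density. We may therefore apply Lemma~\ref{lem:remove} with $N+1$ particles and Lemma~\ref{lem:insert} with $N-1$ particles as well.

\begin{lemma}[Chemical potential]\label{lem:chem}
We have $|\lambda_N|+|\lambda_{N+1}|\lesssim1$.
\end{lemma}

\begin{proof}
Since $\widehat W\ge0$, we have $\sum_j\Phi(x_j)=\sum_{i,j}W(x_i-x_j)\ge0$. Lemma~\ref{lem:remove} with $f_j=1$ and \eqref{eq:phij} then give $\lambda_N\ge-C$.

For the upper bound, take $F=1+\Phi_-$ in Lemma~\ref{lem:insert}. We have $F^2G^2\Phi\le\Phi_+$ and $\ex{\Phi_+}=\ex{\Phi_-}\le\ex{F^2}$. Moreover, $\ex{n}\lesssim1\le\ex{F^2}$. Hence the right side of \eqref{eq:insert} is at most $C\ex{F^2}\le2C\ex{F^2G^2}$, and $\lambda_{N+1}\le 2C$. The remaining two bounds follow by shifting $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $p\ge4$. All norms below are finite, because $\Phi$ and $n$ are bounded for fixed $N$ and $L$.

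\emph{Step 1: negative part of the potential.} We use \eqref{eq:insert} with $F=\Phi_-^{(p-1)/2}$ and \eqref{eq:room} with $F=\Phi_-^p$. By Lemma~\ref{lem:chem} and H\"older's inequality,
\[
\tfrac12\norm{\Phi_-}_p^p\le\ex{G^2\Phi_-^p}\lesssim\norm{\Phi_-}_p^{p-1}+\norm{\Phi_-}_p^{p-3}\norm{n}_p .
\]
Therefore
\begin{equation}\label{eq:step1}
\norm{\Phi_-}_p^3\lesssim1+\norm{n}_p .
\end{equation}

\emph{Step 2: particle number.} Take a non-zero $\eta\in C_c^\infty(\B_{\epsilon/4})$ with $0\le\eta\le1$, and let $m=\sum_j\eta(x_j)^2$. The function $n$ is bounded by an integral of translates of $m$ against $C(1+|y|)^{-4}$. By Minkowski's inequality and translation invariance,
\[
\norm{n}_p\lesssim\norm{m}_p,\qquad\norm{Y}_p\lesssim1+\norm{\Phi_-}_p .
\]
If $\eta(x_j)\ne0$, then \eqref{eq:phij} and Lemma~\ref{lem:mean} give $\phi_j\ge cm-Y-C$. We apply Lemma~\ref{lem:remove} with $F=m^{(p-2)/2}$. As $|\nabla m|^2\lesssim m$, we find
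\[
\ex{m^p}\lesssim\ex{m^{p-1}Y}+\ex{m^{p-2}(1+n)} .
\]
Hence $\norm{m}_p\lesssim1+\norm{\Phi_-}_p$. Combined with \eqref{eq:step1}, this shows that $\norm{n}_p$, $\norm{\Phi_-}_p$ and $\norm{Y}_p$ are bounded for every $p$.

\emph{Step 3: positive part of the potential.} We apply Lemma~\ref{lem:remove} with $\eta=\sqrt\theta$ and $F=\Phi_+^{(p-1)/2}$. If $\theta(x_j)\neq0$, then $\phi_j\ge c\,\Phi_+(0)-C(Y+n)$ by Lemma~\ref{lem:mean}. Using also Lemma~\ref{lem:max} and $\sigma(0)\lesssim n$, we obtain
\[
\rho\ex{\Phi_+^p}\le\ex{\Phi_+^p\sigma}\lesssim\ex{\Phi_+^{p-1}n(Y+n)}+\ex{\Phi_+^{p-3}n^2}.
\]
By Step 2 and H\"older's inequality, $\norm{\Phi_+}_p\lesssim1$.

To conclude, note that $|\phi(y)-\Phi(y)|\le C+\sum_jv(y-x_j)$ and $v\in L^2$. Thus $\int_{\B_1}\phi^2\lesssim1+n^2+\int_{\B_1}\Phi^2$, and the theorem follows from Minkowski's inequality.
\end{proof}

\subsection{Local operators}

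From now on, $r\ge10$ is a fixed radius that may be enlarged finitely many times. We set
\[
\nu(y)=1+\cN(\B_r(y)),\qquad Z(y)=\nu(y)+\int_{\B_r(y)}|\phi| .
\]
By Theorem~\ref{thm:local}, all moments of $Z(y)$ are bounded. Covering $\T$ by unit balls, we get for every $p$
\begin{equation}\label{eq:Z}
\ex{Z^p}\lesssim1,\qquad\Bigl\langle\sum_jZ(x_j)^p\Bigr\rangle\lesssim L^3 .
\end{equation}
The smeared potentials $\Phi$ and $\theta_0*\phi$ and their derivatives at $y$ are bounded by $CZ(y)$. The next lemma extends these bounds to derivatives of $\Psi$.

\begin{lemma}[Weighted Sobolev bounds]\label{lem:sobolev}
Let $\sum'$ denote a sum over the particles in $\B_r$. For all $r$ and $p$, the integral of $\nu(0)^p$ times each of the functions
\[
{\sum_j}'|\nabla_j\Psi|^2,\qquad{\sum_{i\ne j}}'\frac{|\Psi|^2}{|x_i-x_j|^2},\qquad{\sum_{i,j}}'|\nabla_i\nabla_j\Psi|^2,\qquad{\sum_{i\neq j,\,l}}'\frac{|\nabla_l\Psi|^2}{|x_i-x_j|^2}
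\]
is bounded by a constant $C_{r,p}$.
\end{lemma}

\begin{proof}
Let $\eta\ge0$ be smooth, equal to one on $\B_r$ and supported in $\B_{r+1}$. Set $F=(1+\sum_j\eta(x_j))^p$ and $f_j=\eta(x_j)F$. Derivatives of these weights are bounded by weights of the same type with larger $r$ and $p$.

On the support of $f_j$ we have $\phi_j\ge-CZ(0)$, with a larger radius in $Z$. Thus Lemma~\ref{lem:remove} and \eqref{eq:Z} give $\sum_j\norm{\nabla_j(f_j\Psi)}^2\lesssim1$, which implies the first bound. The second follows from Hardy's inequality in the variable $x_j$, applied to $\eta(x_i)f_j\Psi$. In view of \eqref{eq:phij}, it yields $\sum_j\norm{\phi_jf_j\Psi}^2\lesssim1$.

The eigenvalue equation gives
\[
\bigl(-\tfrac12\Delta_j+H_{N-1}-E_{N-1}\bigr)(f_j\Psi)=(\lambda_N-\phi_j)f_j\Psi-\nabla f_j\cdot\nabla\Psi-\tfrac12(\Delta f_j)\Psi .
\]
The operators $-\frac12\Delta_j$ and $H_{N-1}-E_{N-1}$ commute, and both are non-negative on functions antisymmetric in the other particles. Hence $\frac12\norm{\Delta_j(f_j\Psi)}$ is at most the norm of the right side. By the first two bounds, $\sum_j\norm{\Delta_j(f_j\Psi)}^2\lesssim1$. It follows that $\int\nu(0)^p\sum_j'|\Delta_j\Psi|^2\lesssim1$ for all $r$ and $p$. The third bound is now obtained from the inequality $2\norm{\nabla_i\nabla_jg}^2\le\norm{\Delta_ig}^2+\norm{\Delta_jg}^2$ with $g=\eta(x_i)f_j\Psi$. Hardy's inequality, applied to $\eta(x_i)\eta(x_l)f_j\nabla_l\Psi$, gives the fourth.
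\end{proof}

\begin{definition}[Local operator]\label{def:local}
A differential operator on $\T^N$ with smooth coefficients is \emph{local at $y$} if the following holds.
\begin{enumerate}[label=(\roman*)]
\item The coefficient of a derivative in $x_{j_1},\dots,x_{j_l}$ vanishes unless these particles lie in $\B_r(y)$.
\item The $x_j$-gradient of every coefficient vanishes unless $x_j\in\B_r(y)$.
\item The coefficients and their derivatives are bounded by $C\nu(y)^C$, where $C$ depends only on $\rho_\pm$ and the order of the derivative.
\end{enumerate}
\end{definition}

Operators local at points more than $2r+1$ apart commute. The commutator of operators of orders $m$ and $m'$, local at nearby points, is local of order $m+m'-1$. If $A$ is local of order $m$, then $[T,A]$ is local of order $m+1$. Finally, Lemma~\ref{lem:sobolev} shows that a local operator $A$ satisfies
\begin{equation}\label{eq:localbound}
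\norm{A\Psi}\lesssim1\quad(\text{order}\le2),\qquad|\ex{A}|\lesssim1\quad(\text{order}\le4).
\end{equation}
In the second bound, $\ex{A}$ is defined by moving up to two derivatives to the left.

\subsection{Proof of Theorem~\ref{thm:plasmon}}

By \eqref{eq:comm}, we have $H_\#B^*e_k=-D_{\xi^0}\Psi$, where $\xi_j^0=\nabla e_k(x_j)$. Applying $H_\#$ once more produces the term $\xi^0\cdot\nabla U$. Near a collision it is of size $|k|/|x_i-x_j|$, and its gradient is not square integrable. We therefore split the proof into three parts. First, we replace $\xi^0$ by a displacement that moves colliding particles together. We then estimate the kinetic terms, and finally the force.

\subsubsection*{A displacement that preserves collisions}

Let $\Gamma\subset\T$ be the cubic lattice with spacing $L/\lceil L\rceil$. Let $\{\eta_b\}_{b\in\Gamma}$ be a smooth partition of unity with uniformly bounded derivatives and $\eta_b$ supported in $\B_2(b)$.

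\begin{lemma}[Adapted partition of unity]\label{lem:partition}
There are smooth functions $\pi_b(x;X)$, $b\in\Gamma$, symmetric in $X$, with $\sum_b\pi_b=1$ and the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\pi_b$ vanishes for $|x-b|\ge2$ and depends only on the particles in $\B_{10}(b)$. Its derivatives are bounded by $C\nu(b)^C$.
\item For every $j$, $\pi_b(\cdot\,;X)$ is constant on the ball of radius $\frac1{16}(1+\cN(\B_8(x_j)))^{-1}$ about $x_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose smooth functions $0\le\eta,g\le1$ and $0\le\gamma\le2$ as follows. The function $\eta$ equals one on $\B_4$ and is supported in $\B_5$. The function $g(t)$ vanishes for $|t|\le1$ and equals one for $|t|\ge2$. The function $\gamma$ is supported in $(1,2)$ and has integral one. Define
\[
m_b=1+\sum_j\eta(x_j-b),\qquad\psi_b(x;X)=\int_{|x-b|}^\infty\gamma(s)\prod_jg\bigl(16m_b(s-|x_j-b|)\bigr)\dd s .
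\]
For $s\in(1,2)$, only particles with $\frac78\le|x_j-b|\le\frac{17}8$ affect the product. There are fewer than $m_b$ of them, and each affects an interval of length $1/(4m_b)$. Hence $\psi_b$ is smooth, $\psi_b\ge\frac12$ on $\B_1(b)$, and $\psi_b=0$ outside $\B_2(b)$. Its derivatives are bounded by powers of $\nu(b)$.

The integrand vanishes when $s$ is within $1/(16m_b)$ of some $|x_j-b|$. So $\psi_b$ is constant on the ball of that radius about each particle. Moreover, $m_b\le1+\cN(\B_8(x_j))$ unless $\psi_b$ vanishes on $\B_{1/16}(x_j)$. Since the balls $\B_1(b)$ cover $\T$, we can take $\pi_b=\psi_b/\sum_{b'}\psi_{b'}$.
\end{proof}

We now define
\[
\xi_j(X)=\sum_b\pi_b(x_j;X)\nabla e_k(b).
\]
Then $\xi=\xi^0+|k|\zeta$, where $\zeta=\sum_b\zeta^b$ and
\[
\zeta^b_j=\pi_b(x_j;X)\,\frac{\nabla e_k(b)-\nabla e_k(x_j)}{|k|}.
\]
For $|k|\le1$, the operator $D_{\zeta^b}$ is local at $b$. The operators $D_\xi$ and $D_\zeta$ commute with permutations of the particles. By Lemma~\ref{lem:partition}(ii),
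\begin{equation}\label{eq:rigid}
\xi_i=\xi_j\quad\text{near every configuration with }|x_i-x_j|<\frac1{16\nu(x_i)} .
\end{equation}

\subsubsection*{The kinetic terms}

We consider the symmetric operators
\[
A^{(1)}=iD_\zeta,\qquad A^{(2)}=|k|^{-1}[T,D_\xi].
\]
The next lemma shows that they have mild commutators with the singular part of the interaction.

\begin{lemma}[Commutators at collisions]\label{lem:collision}
Let $A$ be $A^{(1)}$ or $A^{(2)}$. Then $A=\sum_bA_b$, where $A_b$ is symmetric, local at $b$ and of order at most two. Moreover, $[U_v,A]=\sum_bS_b$, where $S_b$ is antisymmetric, of order at most one, and satisfies (i) and (ii) of Definition~\ref{def:local}. The coefficients of $S_b$ are bounded by
\[
C\nu(b)^C\Bigl(1+\sum_{i\ne j:\ x_i,x_j\in\B_r(b)}|x_i-x_j|^{-1}\Bigr).
\]
In particular, $\norm{S_b\Psi}\lesssim1$.
\end{lemma}

\begin{proof}
For $A^{(1)}$ take $A_b=iD_{\zeta^b}$ and $S_b=-i\sum_{i<j}(\zeta_i^b-\zeta^b_j)\cdot\nabla v(x_i-x_j)$. The bound follows from $|\zeta^b_i-\zeta_j^b|\lesssim\nu(b)^C|x_i-x_j|$.

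By \eqref{eq:comm}, $A^{(2)}$ is the sum of $-\frac12\dv a\nabla$ and a function, where $a=|k|^{-1}(\nabla\xi+\nabla\xi^{\mathsf T})$. The contribution of $\zeta$ is $\sum_b[T,D_{\zeta^b}]$. The contribution of $\xi^0$ is a one-body operator whose coefficients have bounded derivatives, and we split these coefficients with $\{\eta_b\}$. This defines $A_b$.

Write $v_{ij}=v(x_i-x_j)$ and $\beta^{ij}=a\nabla v_{ij}$. By \eqref{eq:comm}, we can take $S_b=D_{\beta^b}$ with $\beta^b=\frac12\sum_{i\ne j}\eta_b(x_i)\beta^{ij}$. The field $\beta^{ij}$ involves only particles at a bounded distance from $x_i$. It remains to prove that
\begin{equation}\label{eq:beta}
|\beta^{ij}|+|\dv\beta^{ij}|\lesssim\nu(x_i)^C|x_i-x_j|^{-1}.
\end{equation}
This is clear if $|x_i-x_j|\ge1/(16\nu(x_i))$. Otherwise we use the coordinates $z=x_i-x_j$, $(x_i+x_j)/2$ and the remaining positions. By \eqref{eq:rigid}, the term containing $\nabla(\xi_i-\xi_j)$ vanishes, and we are left with
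\[
\beta^{ij}_l=2|k|^{-1}\bigl(\nabla v(z)\cdot\nabla_z\bigr)\xi_l,\qquad l=1,\dots,N .
\]
In particular, $\beta^{ij}_i=\beta^{ij}_j$. So $\beta^{ij}$ has no component in the $z$ direction, and
\[
\dv\beta^{ij}=2|k|^{-1}\nabla v(z)\cdot\nabla_z\dv\xi .
\]
The reflection $z\mapsto-z$ exchanges the two particles. It leaves $\dv\xi$ and every $\xi_l$ with $l\ne i,j$ invariant. By \eqref{eq:rigid}, it also leaves $\xi_i=\xi_j$ invariant. These functions are thus even in $z$, and their $z$-gradients are $O(|k|\nu(x_i)^C|z|)$. Since $|\nabla v(z)|\lesssim|z|^{-2}$, we obtain \eqref{eq:beta}. The last claim follows from Lemma~\ref{lem:sobolev}.
\end{proof}

\begin{lemma}[Energy of the kinetic terms]\label{lem:kinetic}
Let $A$ be $A^{(1)}$ or $A^{(2)}$. Then $A\Psi\in H^1$ and $q(A\Psi)\lesssim L^3$.
\end{lemma}

\begin{proof}
We have $A\Psi\in L^2$ and, in the sense of distributions,
\[
(H_N-E_N)A\Psi=[T,A]\Psi+[U_v,A]\Psi+[U_W,A]\Psi .
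\]
The first term on the right is in $H^{-1}$, and the other two are in $L^2$. By Hardy's inequality, $UA\Psi\in H^{-1}$ as well. Hence $TA\Psi\in H^{-1}$, which means that $A\Psi\in H^1$. Pairing the equation with $A\Psi$ expresses $q(A\Psi)$ as a sum of three terms. For each of them we use the identity
\begin{equation}\label{eq:double}
2\operatorname{Re}\ex{Af,Sf}=\ex{f,[A,S]f},
\end{equation}
valid for smooth $f$, symmetric $A$ and antisymmetric $S$. We pass to $f=\Psi$ by \eqref{eq:friedrichs}.

\emph{The kinetic energy.} The operator $[A,[T,A]]=\sum_{b,b'}[A_b,[T,A_{b'}]]$ is a sum of $O(L^3)$ local operators of order at most four. Its expectation is $O(L^3)$ by \eqref{eq:localbound}.

\emph{The short-range interaction.} If $b$ and $b'$ are far apart, then $A_b$ does not differentiate the coefficients of $S_{b'}$, and conversely. So \eqref{eq:double} gives $\operatorname{Re}\ex{A_b\Psi,S_{b'}\Psi}=0$. Each of the remaining $O(L^3)$ terms is bounded by $\norm{A_b\Psi}\norm{S_{b'}\Psi}\lesssim1$.

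\emph{The long-range interaction.} Let $\sigma_0(y)=\sum_j\theta_0(y-x_j)$ and $Q(y)=[\sigma_0(y),A]$. Up to a constant, $U_W=\frac12\iint V(y-y')\sigma_0(y)\sigma_0(y')$. Since $V*\sigma_0=\theta_0*\phi$, we get
\[
[A,[U_W,A]]=\frac12\int_\T\bigl\{\theta_0*\phi(y),[A,Q(y)]\bigr\}\dd y+\iint V(y-y')Q(y)^*Q(y')\dd y\dd y',
\]
where $\{\cdot,\cdot\}$ is the anticommutator. The operator $[A,Q(y)]$ is symmetric, local at $y$ and of order at most two. By Cauchy--Schwarz, \eqref{eq:Z} and \eqref{eq:localbound}, the first integral has expectation $O(L^3)$.

For the second integral, \eqref{eq:comm} shows that $[f,A]=\mathcal Q[\nabla f]$, where $\mathcal Q[\beta]$ equals $-i\zeta\cdot\beta$ or $D_{a\beta}$. Let $\beta^{y,m}$ be the field whose $j$th entry is $\theta_0(y-x_j)$ times the $m$th unit vector of $\R^3$. Then
\[
Q(y)=-\sum_{m=1}^3\partial_{y_m}J_m(y),\qquad J_m(y)=\mathcal Q[\beta^{y,m}].
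\]
Each $J_m(y)$ is local at $y$ and of order at most one. By Plancherel's theorem, the expectation of the second integral is at most $4\pi\sum_m\int_\T\norm{J_m(y)\Psi}^2\dd y\lesssim L^3$.
\end{proof}

\subsubsection*{The force}

The plasma frequency appears in the following lemma.

\begin{lemma}[Force along the displacement]\label{lem:force}
We have $\xi\cdot\nabla U=\omega_p^2\sum_je_k(x_j)+|k|M$, where $M$ is a smooth symmetric function with $\ex{|\nabla M|^2}\lesssim L^3$.
\end{lemma}

\begin{proof}
We first note a consequence of \eqref{eq:CZ}. Suppose that a field $h$ satisfies $|h(y)|\lesssim Z(y)^C$. By Jensen's inequality, Cauchy--Schwarz and \eqref{eq:Z},
\begin{equation}\label{eq:CZsum}
\Bigl\langle\sum_l|\theta_0*\nabla^2V*h(x_l)|^2\Bigr\rangle\le\Bigl\langle\int_\T\sigma_0|\nabla^2V*h|^2\Bigr\rangle\lesssim\Bigl\langle\int_\T\sigma_0^2\Bigr\rangle^{\frac12}\Bigl\langle\int_\T|h|^4\Bigr\rangle^{\frac12}\lesssim L^3 .
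\end{equation}

Let $\tau=\sum_j\delta_{x_j}-\rho$, so that $-\Delta\phi=4\pi\tau$. We have $\nabla_jU_W=\nabla\Phi(x_j)$, and the Poisson equation gives
\[
\rho\int_\T\nabla e_k\cdot\nabla\Phi=\omega_p^2\,\widehat\theta(k)\sum_je_k(x_j).
\]
Thus $M=M_0+M_1+M_2+M_3$ with
\begin{align*}
M_0&=\omega_p^2\,\frac{\widehat\theta(k)-1}{|k|}\sum_je_k(x_j),&M_1&=\sum_{i<j}\frac{\xi_i-\xi_j}{|k|}\cdot\nabla v(x_i-x_j),\\
M_2&=\sum_j\zeta_j\cdot\nabla\Phi(x_j),&M_3&=\frac1{|k|}\int_\T\nabla e_k\cdot\nabla\Phi\dd\tau .
\end{align*}
Clearly $|\nabla_lM_0|\lesssim1$. By \eqref{eq:rigid}, the terms of $M_1$ vanish for $|x_i-x_j|<1/(16\nu(x_i))$. So $M_1$ is smooth and $|\nabla_lM_1|\lesssim\nu(x_l)^C$. Next,
\[
\nabla_lM_2=\sum_j(\nabla_l\zeta_j)\nabla\Phi(x_j)+\nabla^2\Phi(x_l)\zeta_l-\sum_j\nabla^2W(x_l-x_j)\zeta_j .
\]
The first two terms are $O(Z(x_l)^C)$. The last one is covered by \eqref{eq:CZsum} with $h=\sum_j\zeta_j\theta_0(\cdot-x_j)$.

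Finally, $|k|\nabla_lM_3=\nabla g(x_l)$, where $g=\nabla e_k\cdot\nabla\Phi-\dv W*(\tau\nabla e_k)$. We insert the identity
\[
-4\pi\tau\nabla e_k=\Delta(\phi\nabla e_k)-2\dv(\phi\nabla^2e_k)+\phi\nabla\Delta e_k
\]
and obtain
\[
g(x)=\int_\T\bigl(\nabla e_k(x)-\nabla e_k(y)\bigr)\cdot\nabla\theta(x-y)\,\phi(y)\dd y-\dv(\theta_0*V*h)(x),
\]
with $4\pi h=\theta_0*\bigl(2\dv(\phi\nabla^2e_k)-\phi\nabla\Delta e_k\bigr)$. All derivatives of $e_k$ of order at least two are $O(|k|)$. Hence the gradient of the integral is $O(|k|Z(x))$, and $|h|\lesssim|k|Z$. The lemma now follows from \eqref{eq:Z} and \eqref{eq:CZsum}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plasmon}]
We have $H_\#B^*e_k=-D_\xi\Psi+|k|D_\zeta\Psi\in H^1$. By \eqref{eq:comm},
\[
H_\#D_\xi\Psi=[T,D_\xi]\Psi-(\xi\cdot\nabla U)\Psi .
\]
With Lemma~\ref{lem:force}, we obtain the following identity in the dual of the form domain:
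\[
(H_\#^2-\omega_p^2)B^*e_k=|k|\bigl(H_\#D_\zeta\Psi-A^{(2)}\Psi+M\Psi\bigr).
\]
We apply $H_\#^{1/2}(1+H_\#)^{-1}$ to both sides. By Lemma~\ref{lem:kinetic}, Lemma~\ref{lem:force} and \eqref{eq:ims},
\[
\Bigl\lVert\frac{H_\#^2-\omega_p^2}{1+H_\#}\,H_\#^{\frac12}B^*e_k\Bigr\rVert^2\le3|k|^2\bigl(q(D_\zeta\Psi)+q(A^{(2)}\Psi)+q(M\Psi)\bigr)\lesssim|k|^2L^3 .
\]
Dividing by $N/4$ gives \eqref{eq:plasmon}. The last claim follows because $(\omega+\omega_p)/(1+\omega)\ge c$.
\end{proof}

\subsection{Proof of Corollaries~\ref{cor:eps} to \ref{cor:area}}

In the appendix we show that, for $0<|k|\le1$,
\begin{equation}\label{eq:third}
\int\omega^2\dd\mu_k(\omega)=\omega_p^2+O(|k|^2).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:eps}]
We integrate the identity
\[
\frac1{z^2-\omega^2}=\frac1{z^2-\omega_p^2}+\frac{\omega^2-\omega_p^2}{(z^2-\omega_p^2)^2}+\frac{(\omega^2-\omega_p^2)^2}{(z^2-\omega_p^2)^2(z^2-\omega^2)}
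\]
against $\mu_k$. For $z\in K$ we have $|z^2-\omega^2|\ge c_K(1+\omega)^2$. So \eqref{eq:chihat}, \eqref{eq:third} and \eqref{eq:plasmon} give
\[
\frac{4\pi}{|k|^2}\widehat\chi(k,z)=\frac{\omega_p^2}{z^2-\omega_p^2}+O(|k|^2),
\]
which is the claim for $\varepsilon$. In the free gas the occupied momenta are bounded, so the analog of $\mu_k$ is supported in $[0,C|k|]$. Hence $4\pi|k|^{-2}\widehat\chi_0=\omega_p^2/z^2+O(|k|^2)$. Taking reciprocals, we find
\[
\frac{|k|^2}{4\pi}f_{\rm xc}=\frac{z^2}{\omega_p^2}-\frac{z^2-\omega_p^2}{\omega_p^2}-1+O(|k|^2)=O(|k|^2).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:time}]
Let $g(s)=\sin(t\sqrt s)/\sqrt s$. Then
\[
\bigl|g(\omega^2)-g(\omega_p^2)-g'(\omega_p^2)(\omega^2-\omega_p^2)\bigr|\lesssim(1+t)^2\,\frac{(\omega^2-\omega_p^2)^2}{(1+\omega)^2}.
\]
For $|\omega-\omega_p|\le\omega_p/2$ this is Taylor's formula. For other $\omega$ it follows from $|g|+|g'(\omega_p^2)|\lesssim1+t$. Now integrate against $\mu_k$ and use \eqref{eq:third} and \eqref{eq:plasmon}.
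\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:area}]
By Parseval's identity and translation invariance,
\[
\ex{\phi^2}=\frac{16\pi^2\rho}{L^3}\sum_{k\ne0}\frac{S(k)}{|k|^4},\qquad\Var\cN(\B_R)=\frac\rho{L^3}\sum_{k\ne0}|\widehat{1_{\B_R}}(k)|^2S(k).
\]
The first identity and Theorem~\ref{thm:local} give the upper bound in \eqref{eq:S}. Next, $\norm{B^*e_k}^2=NS(k)/(2|k|^2)$. By Jensen's inequality,
\[
S(k)\ge\frac{|k|^2}2\int\frac{\dd\mu_k}{\omega}\ge\frac{|k|^2}2\Bigl(\int\omega^2\dd\mu_k\Bigr)^{-\frac12},
\]
and \eqref{eq:third} gives the lower bound in \eqref{eq:S}.

For the variance we use
\[
\widehat{1_{\B_R}}(k)=4\pi|k|^{-3}\bigl(\sin(R|k|)-R|k|\cos(R|k|)\bigr).
\]
Its modulus is at most $8\pi R/|k|^2$, which proves the upper bound. For the lower bound, fix $k_1$ so small that $S(k)\ge c$ for $k_1\le|k|\le2k_1$. Keep only those $k$ in this range with $|\cos(R|k|)|\ge\frac12$. If $R$ is large, then $|\widehat{1_{\B_R}}(k)|\ge cR$ for all of them. They lie in spherical shells of thickness comparable to $1/R$, whose total volume is bounded below. If $R\le cL$, these shells contain at least $cL^3$ wave vectors.
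\end{proof}

\appendix
\section{The third-moment sum rule}

We prove \eqref{eq:third}. Put $\hat k=k/|k|$ and $D=D_{\xi^0}$. By definition, $\int\omega^2\dd\mu_k=4N^{-1}q(D\Psi)$. The functions $\xi^0\cdot\nabla U$ and $(\xi^0\cdot\nabla)^2U$ have at most Coulomb singularities. So, as in Lemma~\ref{lem:kinetic},
\[
2q(D\Psi)=\ex{[D^*,[T,D]]}+\ex{(\xi^0\cdot\nabla)^2U}.
\]
By translation invariance, replacing the cosine in $e_k$ by a sine does not change $\mu_k$. Adding the two expressions, we obtain the sum rule \cite{Puff}
\[
\int\omega^2\dd\mu_k=\frac{|k|^4}4+\frac3N\sum_j\norm{k\cdot\nabla_j\Psi}^2+\frac1N\Bigl\langle\sum_{i\ne j}\bigl(1-\cos k\cdot(x_i-x_j)\bigr)(\hat k\cdot\nabla)^2V(x_i-x_j)\Bigr\rangle .
\]
The first two terms are $O(|k|^2)$ by Lemma~\ref{lem:sobolev}. So is the contribution of $v$ to the third, because $|1-\cos(k\cdot x)||\nabla^2v(x)|\lesssim|k|^2/|x|$ and $v$ has compact support.

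For the contribution of $W$, let $w(l)=4\pi\widehat\theta(l)(\hat k\cdot l)^2/|l|^2$ for $l\neq0$, and $w(0)=0$. The terms $i=j$ can be included in the sum, since they vanish. In Fourier variables the contribution is then
\[
\omega_p^2\,\widehat\theta(k)+\frac1{L^3}\sum_{l\ne0}\Bigl(\frac{w(l+k)+w(l-k)}2-w(l)\Bigr)S(l).
\]
The bracket is $O(|k|^2|l|^{-4})$. For $|l|\ge2|k|$ this follows from Taylor's formula and the rapid decay of $\widehat\theta$, and for $|l|\le2|k|\le2$ from the boundedness of $w$. The upper bound in \eqref{eq:S}, which used only Theorem~\ref{thm:local}, shows that the sum is $O(|k|^2)$. Since $\widehat\theta(k)=1+O(|k|^2)$, this proves \eqref{eq:third}.

\begin{thebibliography}{99}

\bibitem{AS} S.~Armstrong and S.~Serfaty. Local laws and rigidity for Coulomb gases at any temperature. {\em Ann. Probab.}, 49:46--121, 2021.

\bibitem{Ben} N.~Benedikter. Bosonic collective excitations in Fermi gases. {\em Rev. Math. Phys.}, 33:2060009, 2021.

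\bibitem{BLPS} N.~Benedikter, S.~Lill, M.~Porta, and B.~Schlein. Upper bound on the correlation energy of a dense Fermi gas in the thermodynamic limit. arXiv:2610.25262, 2026.

\bibitem{BP} D.~Bohm and D.~Pines. A collective description of electron interactions: III. Coulomb interactions in a degenerate electron gas. {\em Phys. Rev.}, 92:609--625, 1953.

\bibitem{CHN} M.~R. Christiansen, C.~Hainzl, and P.~T. Nam. On the effective quasi-bosonic Hamiltonian of the electron gas: collective excitations and plasmon modes. {\em Lett. Math. Phys.}, 112:114, 2022.

\bibitem{Corso} T.~Carvalho Corso. A mathematical analysis of the adiabatic Dyson equation from time-dependent density functional theory. arXiv preprint, May 2023.

\bibitem{FC} R.~P. Feynman and M.~Cohen. Energy spectrum of the excitations in liquid helium. {\em Phys. Rev.}, 102:1189--1204, 1956.

\bibitem{GL} A.~J. Glick and W.~F. Long. High-frequency damping in a degenerate electron gas. {\em Phys. Rev. B}, 4:3455--3460, 1971.

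\bibitem{GS} G.~M. Graf and J.~P. Solovej. A correlation estimate with applications to quantum systems with Coulomb interactions. {\em Rev. Math. Phys.}, 6:977--997, 1994.

\bibitem{GK} E.~K.~U. Gross and W.~Kohn. Local density-functional theory of frequency-dependent linear response. {\em Phys. Rev. Lett.}, 55:2850--2852, 1985.

\bibitem{HO} M.~Hoffmann-Ostenhof and T.~Hoffmann-Ostenhof. ``Schr\"odinger inequalities'' and asymptotic behavior of the electron density of atoms and molecules. {\em Phys. Rev. A}, 16:1782--1785, 1977.

\bibitem{Hormander} L.~H\"ormander. {\em The Analysis of Linear Partial Differential Operators III}. Springer, 1985.

\bibitem{Hunziker} W.~Hunziker. Distortion analyticity and molecular resonance curves. {\em Ann. Inst. H. Poincar\'e Phys. Th\'eor.}, 45:339--358, 1986.

\bibitem{Leble} T.~Lebl\'e. The two-dimensional one-component plasma is hyperuniform. arXiv:2104.05109, 2021.

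\bibitem{Lebowitz} J.~L. Lebowitz. Charge fluctuations in Coulomb systems. {\em Phys. Rev. A}, 27:1491--1494, 1983.

\bibitem{LN} E.~H. Lieb and H.~Narnhofer. The thermodynamic limit for jellium. {\em J. Stat. Phys.}, 12:291--310, 1975.

\bibitem{LRY} E.~H. Lieb, N.~Rougerie, and J.~Yngvason. Rigidity of the Laughlin liquid. {\em J. Stat. Phys.}, 172:544--554, 2018.

\bibitem{Martin} Ph.~A. Martin. Sum rules in charged fluids. {\em Rev. Mod. Phys.}, 60:1075--1127, 1988.

\bibitem{MY} Ph.~A. Martin and T.~Yalcin. The charge fluctuations in classical Coulomb systems. {\em J. Stat. Phys.}, 22:435--463, 1980.

\bibitem{MS} G.~Morchio and F.~Strocchi. Spontaneous breaking of the Galilei group and the plasmon energy gap. {\em Ann. Physics}, 170:310--332, 1986.

\bibitem{OY} D.~H. Ou Yang. Collective behaviors of an electron gas in the mean-field regime. arXiv:2512.24666.

\bibitem{PN} D.~Pines and P.~Nozi\`eres. {\em The Theory of Quantum Liquids I}. Benjamin, 1966.

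\bibitem{Puff} R.~D. Puff. Application of sum rules to the low-temperature interacting boson system. {\em Phys. Rev.}, 137:A406--A416, 1965.

\bibitem{RS} S.~Rota Nodari and S.~Serfaty. Renormalized energy equidistribution and local charge balance in 2D Coulomb systems. {\em Int. Math. Res. Not.}, 2015:3035--3093, 2015.

\bibitem{SW} E.~M. Stein and G.~Weiss. {\em Introduction to Fourier Analysis on Euclidean Spaces}. Princeton University Press, 1971.

\bibitem{Thoma} E.~Thoma. A maximum principle for the Coulomb gas: microscopic density bounds, confinement estimates, and high temperature limits. arXiv preprint, 2025.

\bibitem{TS} S.~Torquato and F.~H. Stillinger. Local density fluctuations, hyperuniformity, and order metrics. {\em Phys. Rev. E}, 68:041113, 2003.

\end{thebibliography}

\end{document}
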